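\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton Resolution with a Weakly Binding Potential]{Soliton Resolution for Defocusing Schr\"odinger Equations with a Weakly Binding Potential}
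\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for $i\partial_tu=-\Delta u+Vu+|u|^{p-1}u$ for every potential $V$ close to a member of an explicit class of critical wells. Each finite-energy solution satisfies
\[
u(t)=e^{-i\theta(t)}Q+e^{it\Delta}u_++o_{H^1}(1),\qquad t\to\infty,
\]
where $Q$ is zero or a positive ground state. No smallness, symmetry or spatial decay is required of the data. The result applies to the cubic equation in $\R^3$, for potentials with a repulsive inverse-square tail, and to all intercritical powers in dimensions $d\ge7$, for compactly supported potentials. The main tool is a time-dependent form of a log-convexity inequality for the spherically averaged density.
\end{abstract}
\maketitle

\section{Introduction}
The soliton resolution conjecture predicts that global solutions of nonlinear dispersive equations eventually split into solitons and radiation. We consider it for
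\begin{equation}\label{eq.NLS}
i\partial_tu=-\Delta u+Vu+|u|^{p-1}u,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
where $d\ge3$ and $1+\frac4d<p<1+\frac4{d-2}$. Since the nonlinearity is repulsive, a soliton has to be held by the potential, and the expected behavior is
\begin{equation}\label{eq.SR}
\lim_{t\to\infty}\bigl\|u(t)-e^{-i\theta(t)}Q-e^{it\Delta}u_+\bigr\|_{H^1}=0
\end{equation}
with $u_+\in H^1$, a real phase $\theta(t)$, and a solution $Q\in H^1$ of
\begin{equation}\label{eq.Q}
-\Delta Q+VQ+|Q|^{p-1}Q=\lambda Q.
\end{equation}
For $V=0$, Ginibre and Velo~\cite{GV} proved \eqref{eq.SR} with $Q=0$. When $-\Delta+V$ has a bound state, results of this kind are available for small data~\cite{SW,GNT} and, for the cubic equation in $\R^3$, for small mass~\cite{Nak,MMS}.

For large data the difficulty is to identify the part that does not radiate. Tao~\cite{Tao2} showed that if $V\in C_c^\infty$, $d\ge11$ and $u$ is radial, then $u(t)-e^{it\Delta}u_+$ approaches a compact set independent of $u_0$. He left open whether this set consists of solitons, and raised the problem of establishing the conjecture for specific $p$, $d$ and $V$, possibly by rigorous numerics. See~\cite{Tao1,SWu,HJW} for related work on large solutions. Complete resolutions are known for some Schr\"odinger-type equations with a self-dual or integrable structure~\cite{KKO,KK}, and for the radial wave equation with a potential~\cite{JLX}. We know of no earlier specified potential carrying solitons for which \eqref{eq.SR} has been proved for all solutions of \eqref{eq.NLS}.

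The purpose of this paper is to prove \eqref{eq.SR} for all data, for open sets of such potentials. The argument does not use numerics. It starts from an idea that Goto~\cite{Goto} introduced to study the electron density of atoms.

We now fix the setting. Throughout, the dimension $d$, the power $p$ and a constant $c$ satisfy one of the following conditions:
\begin{enumerate}
\item[(A)] $d=3$, $p=3$ and $c>15/4$;
\item[(B)] $d\ge7$, $1+\frac4d<p<1+\frac4{d-2}$ and $c=0$.
\end{enumerate}
In both cases
\[
\nu:=\sqrt{c+(d-2)^2/4}>2,\qquad n:=2\nu+1>5.
\]
We write $r=|x|$ and $\jx=(1+r^2)^{1/2}$, and we consider potentials in
\[
\cV:=\{V\in C^\infty(\R^d;\R)\colon V(x)=c\,r^{-2}\text{ for } r\ge1\}.
\]
By scaling, the radius $1$ can be replaced by any other. For $V\in\cV$, equation \eqref{eq.NLS} has a unique global solution $u\in C(\R;H^1)$. It is bounded in $H^1$ and conserves
\[
M(u):=\int|u|^2\,dx,\qquad E(u):=\int\Bigl(|\nabla u|^2+V|u|^2+\frac2{p+1}|u|^{p+1}\Bigr)dx;
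\]
see~\cite{Caz}. We call $V_*$ a \emph{critical well} if $V_*=\Delta\phi/\phi$, where $\phi\in C^\infty(\R^d)$ is positive and radial and
\begin{equation}\label{eq.gamma}
\gamma(r):=-\frac{r\phi'(r)}{\phi(r)}\ \text{ is nondecreasing},\qquad \gamma(r)=\nu+\frac{d-2}2\ \text{ for } r\ge1.
\end{equation}
Then $V_*\in\cV$ and $\jx\phi\in L^2$, and we normalize $\|\phi\|_2=1$. Every smooth $\gamma$ which obeys \eqref{eq.gamma} and vanishes near $r=0$ defines a critical well.

Our main result is the following.

\begin{theorem}\label{thm.main}
Assume {\rm(A)} or {\rm(B)}, and let $V_*$ be a critical well. There is $\delta>0$ such that the following holds for all $V\in\cV$ with $\|V-V_*\|_{C^1}\le\delta$.

For every $u_0\in H^1(\R^d)$, the solution of \eqref{eq.NLS} satisfies \eqref{eq.SR} for some $u_+\in H^1$, $\theta$ and $Q$. Either $Q=0$, or $Q$ is a positive solution of \eqref{eq.Q} with $\lambda\le0$ and $\theta'(t)\to\lambda$. The profile $Q$ is determined by its mass, which equals $M(u_0)-M(u_+)$.

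Moreover, if $\int(V-V_*)\phi^2\,dx<0$, then $e_0:=\inf\operatorname{spec}(-\Delta+V)<0$, positive solutions of \eqref{eq.Q} exist for all $\lambda\in(e_0,0)$, and $Q\ne0$ whenever $E(u_0)<0$.
\end{theorem}

Neither $V$ nor $u_0$ has to be radial, and $\delta$ does not depend on $u_0$. Negative times are covered by time reversal.

\begin{remark}
The small parameter in Theorem~\ref{thm.main} is the distance of $V$ from $V_*$. The solitons that occur are small, but this is a conclusion: we show that a solution of any size radiates all of its mass except for at most $C\delta^{2/(p-1)}$. We do not prove the conjecture for deep wells, nor for compactly supported potentials in $d\le6$, and we obtain no rate in \eqref{eq.SR}.
\end{remark}

In case (B), the usual bump potentials are critical wells at the coupling where they start to bind.

\begin{theorem}\label{thm.well}
Assume {\rm(B)}. Let $W\in\cV$ be nonzero, radial and nonincreasing, and suppose that $r^2W(r)$ is nondecreasing on some interval $[0,r_0]$ and nonincreasing on $[r_0,\infty)$. Put $g_*:=\sup\{g\colon-\Delta-gW\ge0\}$. Then $-g_*W$ is a critical well, and there is $g^*>g_*$ such that, for $V=-gW$:
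\begin{enumerate}
\item if $0\le g\le g_*$, every solution satisfies \eqref{eq.SR} with $Q=0$;
\item if $g_*<g<g^*$, every solution satisfies \eqref{eq.SR}, and $Q\neq0$ on a nonempty open set of data.
\end{enumerate}
\end{theorem}

An example is $W=\exp(-1/(1-r^2))$ for $r<1$, extended by zero.

Theorem~\ref{thm.main} is proved in Section~\ref{sect.main}. Goto~\cite{Goto} applies a virial identity to the radial field $\mathbf 1_{\{r\ge R\}}x/r$, discards the repulsive interaction, which has a favorable sign, and uses the Cauchy--Schwarz inequality to obtain a closed log-convexity inequality for the spherically averaged density. This inequality carries information from a finite radius to infinity. A defocusing nonlinearity has the same favorable sign, and Lemma~\ref{lem.virial} is a time-dependent version of the argument. We apply it twice to solutions with precompact orbit. The first application confines them to a length scale that is independent of their size. The second compares their density with $\phi^2$ and shows that they are small. A Strichartz estimate then shows that two such solutions with equal mass differ only by a phase. This step needs no spectral gap, which matters because $\lambda=0$ is allowed in \eqref{eq.Q}.

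Several other ingredients come from earlier work. The reduction to precompact orbits by pairing the past and future Duhamel formulas follows Tao~\cite{Tao1,Tao2}, who treated $d\ge5$. In case (A) the free dispersion is too slow for his argument, and we supplement it with the virial inequality. Tao~\cite{Tao2} also used growing virial weights to bound the mass, and proved the decay rate of Lemma~\ref{lem.tail} for radial solutions and $c=0$, with a constant depending on the energy. Bounded weights combined with a Hardy-type completion of the square were used by Lenzmann and Lewin~\cite{LL} for the Hartree equation.

Section~\ref{sect.well} contains the proof of Theorem~\ref{thm.well}.

\section{Proof of Theorem~\ref{thm.main}}\label{sect.main}
We call a solution \emph{compact} if $\{u(t)\colon t\in\R\}$ is precompact in $H^1$. We first classify the compact solutions. Until the end of the proof of Proposition~\ref{prop.rigid}, constants depend only on $d$, $p$, $V_*$ and an upper bound for $\|V-V_*\|_{C^1}$, and \emph{not on the solution}. We fix a smooth $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$, and set $\zeta_R:=\zeta(r/R)$.

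For a solution $u$, let $\tilde u(t,r,\omega):=r^{(d-1)/2}u(t,r\omega)$ and
\[
P:=\int_{\s^{d-1}}|\tilde u|^2\,d\omega,\qquad
D:=\int_{\s^{d-1}}|\partial_r\tilde u|^2\,d\omega,\qquad
J:=2\Im\int_{\s^{d-1}}\overline{\tilde u}\,\partial_r\tilde u\,d\omega.
\]
For a bounded Lipschitz function $\chi(r)$, the continuity equation gives
\begin{equation}\label{eq.cont}
\frac d{dt}\int_0^\infty\chi P\,dr=\int_0^\infty\chi'J\,dr.
\end{equation}
For a real function $h(r)$ we put
\begin{equation}\label{eq.G}
G:=\int_{\s^{d-1}}|2\partial_r\tilde u-h\tilde u|^2\,d\omega=4D-2hP'+h^2P,\qquad\text{so that}\quad J^2\le PG.
\end{equation}
The inequalities $G\ge0$ are the linearized form of the bound $(P')^2\le4PD$ used in~\cite{Goto}.

\begin{lemma}[Virial inequality]\label{lem.virial}
Let $V\in\cV$, let $V_1$ be either $cr^{-2}$ or $V_*$, and put $\cU:=V_1+\frac{(d-1)(d-3)}{4r^2}$. Suppose that $a,a'\ge0$, that the field $a(r)x/r$ is $C^3$ and bounded together with its derivatives of order at most three, and that $h\in C^1(0,\infty)$ with $r|h|+r^2|h'|$ bounded. Then $\Pi_a(t):=\int_0^\infty aJ\,dr$ is bounded in $t$, and
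\begin{equation}\label{eq.virial}
\frac{d\Pi_a}{dt}\ge\int_0^\infty(a'G+\ell P)\,dr-2\int a\,\partial_r(V-V_1)|u|^2\,dx+\frac{2(p-1)}{p+1}\int a'|u|^{p+1}\,dx,
\end{equation}
where $\ell:=-a'''-2(a'h)'-a'h^2-2a\,\cU'$.
\end{lemma}

\begin{proof}
We have $|\Pi_a|\le2\|au\|_2\|\nabla u\|_2$. Let $\sigma:=a'+(d-1)a/r\ge a'$. The standard localized virial identity for $H^1$ solutions (see, e.g.,~\cite{Tao2}) is
\[
\frac{d\Pi_a}{dt}=\int\Bigl(4a'|\partial_ru|^2+\frac{4a}{r^3}|\nabla_{\s^{d-1}}u|^2-(\Delta\sigma+2a\partial_rV)|u|^2+\frac{2(p-1)}{p+1}\sigma|u|^{p+1}\Bigr)dx.
\]
We drop the angular term and insert
\begin{align*}
r^{d-1}\int_{\s^{d-1}}|\partial_ru|^2\,d\omega&=D-\frac{d-1}{2r}P'+\frac{(d-1)^2}{4r^2}P,\\
\Delta\sigma&=a'''+\frac{2(d-1)}ra''+(d-1)(d-3)\Bigl(\frac{a'}{r^2}-\frac a{r^3}\Bigr).
\end{align*}
An integration by parts gives
\[
\int\bigl(4a'|\partial_ru|^2-(\Delta\sigma+2aV_1')|u|^2\bigr)dx=\int_0^\infty\bigl(4a'D-(a'''+2a\,\cU')P\bigr)dr.
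\]
Substituting $4D=G+2hP'-h^2P$ and integrating by parts again, we obtain \eqref{eq.virial}. All boundary terms are $O(P/r)$. They vanish along suitable sequences $r\to0$ and $r\to\infty$, because $\int P r^{-2}\,dr<\infty$ by Hardy's inequality.
\end{proof}

Our first weight is a smooth substitute for $\mathbf 1_{\{r\ge R\}}$:
\[
a_R(r):=\frac{r^n}{(R^2+r^2)^{n/2}},\qquad h:=\frac2r-\frac{a_R'}{a_R}.
\]
With these choices we write $\Pi_R:=\Pi_{a_R}$ and
\[
\cD_R(t):=\int_0^\infty a_R'\Bigl(G+\frac{2P}{R^2}\Bigr)dr.
\]
Note that $a_R'$ is comparable to $R^{-1}(r/R)^{n-1}$ for $r\le2R$.

\begin{lemma}\label{lem.mono}
For every solution, with mass $M$, and every $R\ge1$,
\begin{equation}\label{eq.mono}
\frac{d\Pi_R}{dt}\ge\cD_R-CMR^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
Take $V_1=cr^{-2}$, so that $-2\,\cU'=n(n-2)r^{-3}$. Let $y:=R^2/(R^2+r^2)$ and $k:=ra_R'/a_R=ny$, and let a dot denote $r\,d/dr$. Then $h=(2-k)/r$ and
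\begin{align*}
r^3a_R'''/a_R&=k(k-1)(k-2)+3(k-1)\dot k+\ddot k,\\
r^3(a_R'h)'/a_R&=-k(k-2)^2-2(k-1)\dot k,\qquad r^3a_R'h^2/a_R=k(k-2)^2.
\end{align*}
Since $\dot y=-2y(1-y)$ and $\ddot y=4y(1-y)(1-2y)$, we find
\begin{align*}
r^3\ell/a_R&=n(n-2)-k(k-2)+(k-1)\dot k-\ddot k\\
&=n(1-y)\bigl[(n-4)(1-y)(1+2y)+2+2y\bigr]\ge2n(1-y).
\end{align*}
This says that $\ell\ge2a_R'/R^2$. Finally, $V-V_1$ vanishes for $r\ge1$, and $|a_R\partial_r(V-V_1)|\le CR^{-n}r^{n-3}$ for $r\le1$.
\end{proof}

\begin{lemma}[Localization]\label{lem.tail}
Let $u$ be a compact solution of mass $M$. Then, for all $t\in\R$ and $R\ge1$,
\begin{gather}
\int_{r\ge R}|u(t)|^2\,dx\le CMR^{3-n},\label{eq.tail}\\
\|\jx u(t)\|_2^2+\|u(t)\|_{H^1}^2\le CM.\label{eq.norms}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi_R:=\min\{r/R,1\}^n\ge a_R$, and define
\[
m_R(t):=\int_0^\infty\chi_RP\,dr,\qquad\mu(R):=\sup_tm_R(t),\qquad\varpi(R):=\sup_t|\Pi_R(t)|.
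\]
The function $\mu$ is nonincreasing. By compactness, $\mu(R)$ and $\varpi(R)$ tend to $0$ as $R\to\infty$.

We first estimate $\varpi$. The function $b_R(r):=\int_0^r(a_R-a_{2R})\,ds$ satisfies $0\le b_R\le CR\chi_R$. By \eqref{eq.cont}, $\Pi_R-\Pi_{2R}$ is the time derivative of $\int b_RP\,dr$. Hence \eqref{eq.mono} gives, for any $T>0$,
\[
\Pi_R(t)\le\frac1T\int_t^{t+T}\Pi_R\,ds+CMTR^{-n}\le\varpi(2R)+\frac{CR\mu(R)}T+CMTR^{-n}.
\]
Averaging over $[t-T,t]$ instead gives the same bound for $-\Pi_R(t)$. Optimizing in $T$, we get $\varpi(R)\le\varpi(2R)+C(M\mu(R)R^{1-n})^{1/2}$. Summation over $R,2R,4R,\dots$ yields
\[
\varpi(R)\le C\bigl(M\mu(R)R^{1-n}\bigr)^{1/2}.
\]
We now integrate \eqref{eq.mono} over $I=[t,t+R^2]$ and obtain
\begin{equation}\label{eq.intD}
R\int_I\cD_R\,ds\le C\bigl(M\mu(R)R^{3-n}\bigr)^{1/2}+CMR^{3-n}.
\end{equation}

We have $0\le\chi_R'\le Ca_R'$ and $\chi_R-\chi_{2R}\le CRa_R'$. Also $2|J|\le R(G+P/R^2)$ by \eqref{eq.G}. Therefore
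\[
\Bigl|\frac{dm_R}{dt}\Bigr|\le CR\,\cD_R,\qquad m_R\le m_{2R}+CR^3\cD_R,
\]
and consequently
\[
m_R(t)\le\frac1{R^2}\int_Im_R\,ds+\int_I\Bigl|\frac{dm_R}{ds}\Bigr|ds\le\mu(2R)+CR\int_I\cD_R\,ds.
\]
Using \eqref{eq.intD} and summing over dyadic radii once more, we arrive at
\[
\mu(R)\le C\bigl(M\mu(R)R^{3-n}\bigr)^{1/2}+CMR^{3-n}.
\]
Thus $\mu(R)\le CMR^{3-n}$, which proves \eqref{eq.tail}.

Since $n>5$, \eqref{eq.tail} implies $\|\jx u(t)\|_2^2\le CM$. The variance identity~\cite[Sect.~6.5]{Caz} and $d(p-1)>4$ give
\[
\frac{d^2}{dt^2}\|xu\|_2^2=8\|\nabla u\|_2^2-4\int(x\cdot\nabla V)|u|^2dx+\frac{4d(p-1)}{p+1}\|u\|_{p+1}^{p+1}\ge8E(u)-CM.
\]
The variance is bounded, so $E(u)\le CM$. Hence $\|\nabla u(t)\|_2^2\le CM$.
\end{proof}

The second weight is adapted to the critical well.

\begin{lemma}[Smallness]\label{lem.small}
The mass of a compact solution satisfies
\[
M^{(p-1)/2}\le C\sup_{x\neq0}\bigl(\partial_r(V-V_*)(x)\bigr)_+.
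\]
\end{lemma}

\begin{proof}
Take $V_1=V_*$ and
\[
P_*:=r^{d-1}\phi^2,\qquad h:=\frac{P_*'}{P_*},\qquad a(r):=\frac1{P_*(r)}\int_0^rP_*\,ds=r\int_0^1\tau^{d-1}\frac{\phi(\tau r)^2}{\phi(r)^2}\,d\tau.
\]
The last formula shows that $a(r)x/r$ is smooth on $\R^d$. By \eqref{eq.gamma} and $\gamma(0)=0$, the ratio
\[
\frac{\phi(\tau r)}{\phi(r)}=\exp\int_\tau^1\gamma(sr)\frac{ds}s
\]
is at least $1$ and is nondecreasing in $r$. Hence $a/r$ is nondecreasing, and $a'\ge a/r\ge1/d$.

The equation $\Delta\phi=V_*\phi$ is equivalent to $4\,\cU=2h'+h^2$. Substituting this into the definition of $\ell$, we get
\[
\ell=-(a'+ah)''-h\,(a'+ah)'.
\]
Since $a'+ah=1$, it follows that $\ell=0$.

The weight $a$ is unbounded and has to be truncated. For $r\ge1$, $P_*$ is a multiple of $r^{2-n}$, so $a=\alpha r^{n-2}-r/(n-3)$ for some $\alpha>0$. For $L\ge1$ we apply Lemma~\ref{lem.virial} to $a^L(r):=\int_0^r(1-\zeta_L)a'\,ds$, keeping the same $h$. The corresponding function $\ell^L$ vanishes for $r\le L$, and $|\ell^L|\le CL^{n-5}$ for $r\ge L$. By \eqref{eq.tail},
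\[
\int_0^\infty\ell^LP\,dr\ge-CML^{-2}.
\]
Again by \eqref{eq.tail}, there is $R_1$, independent of $u$ and $t$, such that the ball $r\le R_1$ contains half of the mass. H\"older's inequality then gives $\int_{r\le R_1}|u|^{p+1}dx\ge C^{-1}M^{(p+1)/2}$. For $L\ge R_1$ and all $t$, we conclude that
\[
\frac{d\Pi_{a^L}}{dt}\ge C^{-1}M^{(p+1)/2}-CM\sup\bigl(\partial_r(V-V_*)\bigr)_+-CML^{-2}.
\]
The right side is independent of $t$ and $\Pi_{a^L}$ is bounded, so the right side is nonpositive. Now let $L\to\infty$.
\end{proof}

Next we need linear estimates. Let $q:=2d/(d-2)$ and $q':=2d/(d+2)$, and let $X:=L^{q,2}$ and $X':=L^{q',2}$ be the Lorentz spaces. They are dual to each other, $H^1\subset X$, and
\[
\|f\|_q+\|r^{-1}f\|_2\le C\|f\|_X,\qquad\|f\|_{X'}\le C\min\{\|f\|_{q'},\|rf\|_2\}.
\]
Let $H_c:=-\Delta+cr^{-2}$, with form domain $H^1$. We use the following results of Bouclet and Mizutani~\cite[Thms.~2.8 and~2.11]{BM}, which hold for every $c\ge0$ and so include $H_0=-\Delta$. For $z\in\C\setminus[0,\infty)$, any interval $I$ and any $t_0\in I$,
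\begin{gather}
\|(H_c-z)^{-1}f\|_X\le C\|f\|_{X'},\label{eq.res}\\
\|w\|_{L^\infty(I;L^2)}+\|w\|_{L^2(I;X)}\le C\|w(t_0)\|_2+C\|(i\partial_t-H_c)w\|_{L^2(I;X')}.\label{eq.str}
\end{gather}

Put $H_*:=-\Delta+V_*$. The identity $\ip f{H_*f}=\int\phi^2|\nabla(f/\phi)|^2dx$ shows that $H_*\ge0$ and $\ker H_*=\C\phi$. Let $\Lambda f:=f-\ip\phi f\phi$. Since $\jx\phi\in L^2$, this projection is bounded on $X$, on $X'$ and on $\jx^{\pm1}L^2$.

\begin{lemma}\label{lem.linear}
If $w(t)\perp\phi$ for all $t\in I$, then \eqref{eq.str} holds with $H_*$ in place of $H_c$. Moreover,
\begin{equation}\label{eq.coer}
\|\nabla f\|_2^2\le C\ip f{H_*f}\qquad\text{for } f\in H^1,\ f\perp\phi.
\end{equation}
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq.kato}
\sup_{z\in\C\setminus[0,\infty)}\bigl\|\jx^{-1}(H_*-z)^{-1}\Lambda\jx^{-1}\bigr\|_{L^2\to L^2}<\infty.
\end{equation}
Koch and Tataru~\cite{KT} proved that a Schr\"odinger operator with potential in $L^{(d+1)/2}(\R^d)$ has no positive eigenvalue. This applies to $H_*$. Since $|V_*|\le C\jx^{-2}$, the limiting absorption principle~\cite{Agmon}, together with a Neumann series for large $|z|$, gives the bound for $z$ outside any neighborhood of $0$.

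If \eqref{eq.kato} fails, there are therefore $z_j\to0$ and $\psi_j\in H^2$ such that
\[
\psi_j\perp\phi,\qquad\|\jx^{-1}\psi_j\|_2=1,\qquad\|\jx(H_*-z_j)\psi_j\|_2\to0.
\]
By elliptic regularity, a subsequence converges in $H^1_{\rm loc}$, and weakly in $\jx L^2$, to some $\psi$ with $H_*\psi=0$ and $\ip\phi\psi=0$. Applying \eqref{eq.res} to
\[
(H_c-z_j)(\zeta_1\psi_j)=\zeta_1(H_*-z_j)\psi_j-[\Delta,\zeta_1]\psi_j,
\]
we get $\|\psi_j\|_X\le C\|\psi_j\|_{H^1(r<2)}+o(1)$. Hence $\psi\ne0$. On the other hand, testing $H_*\psi=0$ with $(1-\zeta_L)^2\psi$ gives
\[
\int\phi^2\Bigl|\nabla\frac{(1-\zeta_L)\psi}\phi\Bigr|^2dx=\int|\nabla\zeta_L|^2|\psi|^2dx\le C\int_{r\ge L}\frac{|\psi|^2}{r^2}dx\to0\qquad(L\to\infty).
\]
So $\psi$ is a multiple of $\phi$, which is a contradiction. This proves \eqref{eq.kato}.

Letting $z\uparrow0$ along the negative axis, we obtain $\|\jx^{-1}f\|_2^2\le C\ip f{H_*f}$ for $f\perp\phi$. Together with $|V_*|\le C\jx^{-2}$, this gives \eqref{eq.coer}.

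For the Strichartz estimate we follow the method of~\cite{RS,BM}. By Plancherel's theorem in time, \eqref{eq.kato} implies
\begin{equation}\label{eq.smooth}
\Bigl\|\jx^{-1}\int_{t_0}^te^{-i(t-s)H_*}\Lambda f(s)\,ds\Bigr\|_{L^2(I;L^2)}\le C\|\jx f\|_{L^2(I;L^2)}.
\end{equation}
Let $f:=(i\partial_t-H_*)w$ and $K:=\|w(t_0)\|_2+\|f\|_{L^2(I;X')}$. Let $w_0$ solve $(i\partial_t+\Delta)w_0=f$ with $w_0(t_0)=w(t_0)$. Then $\|w_0\|_{L^2(I;X)}\le CK$ by \eqref{eq.str}, and $(i\partial_t-H_*)(w-w_0)=V_*w_0$. Writing $w=\Lambda w_0+\Lambda(w-w_0)$ and using \eqref{eq.smooth}, we find $\|\jx^{-1}w\|_{L^2(I;L^2)}\le CK$. Thus $(i\partial_t+\Delta)w=f+V_*w$ has norm at most $CK$ in $L^2(I;X')$, and \eqref{eq.str} for $-\Delta$ completes the proof.
\end{proof}

\begin{proposition}[Rigidity]\label{prop.rigid}
Let $\|V-V_*\|_{C^1}\le\delta$ with $\delta>0$ sufficiently small. Then every nonzero compact solution has the form $e^{-i(\lambda t+\theta_0)}Q$, where $\lambda\le0$ and $Q>0$ solves \eqref{eq.Q}. Two such solutions with the same mass have the same $Q$.
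\end{proposition}

\begin{proof}
Let $N(f):=(V-V_*)f+|f|^{p-1}f$, so that $i\partial_tu=H_*u+N(u)$. By Lemmas~\ref{lem.tail} and~\ref{lem.small}, a compact solution of mass $M>0$ satisfies, for all $t$,
\begin{equation}\label{eq.apriori}
\|u(t)\|_X+\|u(t)\|_{X'}\le C\sqrt M,\qquad\|u(t)\|_{H^1}^{p-1}\le C\delta.
\end{equation}
Since $2<d(p-1)/2<q$, the H\"older and Sobolev inequalities give
\begin{equation}\label{eq.lip}
\|N(f_1)-N(f_2)\|_{X'}\le C\delta\|f_1-f_2\|_X
\end{equation}
whenever $f_1$ and $f_2$ obey the second bound in \eqref{eq.apriori}.

We first show that the component along $\phi$ dominates at all times. Let $I$ be any interval of length $1/\delta$. We have $(i\partial_t-H_*)\Lambda u=\Lambda N(u)$ and $\|\Lambda N(u)\|_{L^2(I;X')}\le C\sqrt{\delta M}$. Lemma~\ref{lem.linear} gives $\|\Lambda u\|_{L^2(I;X)}\le C\sqrt M$, so $\|\Lambda u(t_0)\|_X\le C\sqrt{\delta M}$ for some $t_0\in I$. By duality and \eqref{eq.apriori}, $\|\Lambda u(t_0)\|_2^2\le C\sqrt\delta\,M$. A second application of Lemma~\ref{lem.linear}, starting from $t_0$, extends this bound to all of $I$. For small $\delta$ we may therefore write
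\[
\ip\phi{u(t)}=b(t)e^{-i\theta(t)},\qquad b(t)\ge\tfrac12\sqrt M,
\]
with real $b,\theta\in C^1(\R)$. Put $U:=e^{i\theta}u=b\phi+\eta$ and $\lambda(t):=\theta'(t)$. Then $\eta\perp\phi$ and
\begin{equation}\label{eq.mod}
\lambda b=\Re\ip\phi{N(U)},\qquad(i\partial_t+\lambda-H_*)\eta=\Lambda N(U).
\end{equation}
In particular, $|\lambda|\le C\delta$.

Now take two compact solutions $u_1,u_2$ of the same mass $M$, decompose both in this way, and let $w:=\eta_1-\eta_2$. From $b_j^2+\|\eta_j\|_2^2=M$ we get
\[
(b_1+b_2)|b_1-b_2|=|\Re\ip{\eta_1+\eta_2}w|\le C\sqrt M\,\|w\|_X.
\]
Hence $|b_1-b_2|+\|U_1-U_2\|_X\le C\|w\|_X$. By \eqref{eq.lip} and the first equation in \eqref{eq.mod},
\[
b_1|\lambda_1-\lambda_2|\le|\lambda_1b_1-\lambda_2b_2|+|\lambda_2||b_1-b_2|\le C\delta\|w\|_X.
\]
The second equation in \eqref{eq.mod} gives
\[
(i\partial_t-H_*)(e^{-i\theta_1}w)=e^{-i\theta_1}\bigl[\Lambda(N(U_1)-N(U_2))-(\lambda_1-\lambda_2)\eta_2\bigr].
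\]
Since $\|\eta_2\|_{X'}\le Cb_1$, the right side has $X'$ norm at most $C\delta\|w\|_X$. We apply Lemma~\ref{lem.linear} on a bounded interval, absorb this term, and let the interval grow. The result is
\begin{equation}\label{eq.contr}
\|w\|_{L^\infty(\R;L^2)}+\|w\|_{L^2(\R;X)}\le C\|w(t_0)\|_2\qquad\text{for every } t_0\in\R.
\end{equation}
In particular $\inf_t\|w(t)\|_X=0$. As $\|w\|_2^2\le C\sqrt M\|w\|_X$, the right side of \eqref{eq.contr} can be made arbitrarily small. Thus $w=0$ and $U_1=U_2$.

Taking for $u_2$ the time translates of $u_1$, we see that $U=:Q$ is independent of $t$. By \eqref{eq.mod} so is $\lambda$, and $Q$ solves \eqref{eq.Q}. We have also shown that $Q$ depends only on $M$.

It remains to prove positivity. The function $Q$ is an eigenfunction of $H_*+Y$, where $Y:=V-V_*+|Q|^{p-1}$. Since $p$ is energy-subcritical, elliptic regularity gives $Q\in L^\infty$. Hence $V_*+Y\in L^{(d+1)/2}$, and $\lambda\le0$ by~\cite{KT}. Moreover $\|Y\|_{d/2}\le C\delta$, so \eqref{eq.coer} shows that the form of $H_*+Y$ is strictly positive on nonzero functions orthogonal to $\phi$. The spectral subspace of $H_*+Y$ for $(-\infty,0]$ therefore has dimension at most one, and $Q$ is the ground state. It is thus a multiple of a positive function, and $\ip\phi Q=b>0$ gives $Q>0$.
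\end{proof}

We turn to general solutions. From now on $V\in\cV$ and the solution $u$ are fixed, and constants may depend on both. We recall two facts from the Cauchy theory~\cite[Ch.~4]{Caz}. Solutions are unique in $L^\infty(I;H^1)$. Also, $u$ and $\nabla u$ are bounded in $L^2(I;L^q)$, uniformly over intervals $I$ of a given length.

Let $F(u):=Vu+|u|^{p-1}u$. In case (A), $F(u(t))$ is bounded in $L^1$, and we set $\beta:=3/2$. In case (B) we have $p<2$, $F(u(t))$ is bounded in $W^{1,2/p}$, and we set $\beta:=d(p-1)/2>2$. In each case $\beta$ is the exponent in the corresponding free dispersive estimate. Since $\beta>1$, Duhamel's formula shows that $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$ as $t\to\infty$, and that for every Schwartz function $f$
\begin{equation}\label{eq.weak}
\sup_{t\ge0,\ y\in\R^d}\bigl|\ip{f(\cdot-y)}{e^{-iT\Delta}u(t+T)-e^{it\Delta}u_+}\bigr|\le C_fT^{1-\beta}.
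\end{equation}

\begin{lemma}\label{lem.nobubble}
For $2<\rho<q$, the set $\{u(t)\colon t\ge0\}$ is precompact in $L^\rho$.
\end{lemma}

\begin{proof}
By Rellich's theorem it suffices to show that $\sup_{t\ge0}\|\zeta_Ru(t)\|_\rho\to0$ as $R\to\infty$. Suppose not. We use the standard inequality
\[
\|f\|_\rho\le C\sup_y\|f\|_{L^2(|x-y|<1)}^\kappa\|f\|_{H^1}^{1-\kappa},
\]
valid for some $\kappa>0$. It provides $t_j\ge0$ and $|y_j|\to\infty$ such that $u(t_j,\cdot+y_j)$ has a nonzero weak limit. By the Arzel\`a--Ascoli theorem we may assume that $u(t_j+t,\cdot+y_j)\wto U(t)$ in $H^1$ for all $t$, with convergence in $L^2_{\rm loc}$ locally uniformly in $t$. Then $U$ is a nonzero solution of \eqref{eq.NLS} with $V=0$.

Since $(e^{it_j\Delta}u_+)(\cdot+y_j)\wto0$, \eqref{eq.weak} implies that $e^{-iT\Delta}U(T)\wto0$ as $T\to\infty$. By the scattering theorem of~\cite{GV}, $e^{-iT\Delta}U(T)$ converges strongly in $H^1$. Conservation of mass now gives $U=0$, a contradiction.
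\end{proof}

To pass from $L^\rho$ to $H^1$, we use three choices of a Hilbert space $\mathcal H$, a unitary group $S$ on it, and a bounded nonnegative $S$-invariant form $\mathcal B$:
\begin{enumerate}
\item[(i)] in case (B), $\mathcal H=H^1$, $S(t)=e^{it\Delta}$, and $\mathcal B$ is the inner product;
\item[(ii)] in case (A), $\mathcal H=L^2$, $S(t)=e^{-itH_c}$, and $\mathcal B$ is the inner product;
\item[(iii)] in case (A), $\mathcal H=H^1$, $S(t)=e^{it\Delta}$, and $\mathcal B(f_1,f_2)=\ip{\nabla f_1}{\zeta(\sqrt{-\Delta})\nabla f_2}$.
\end{enumerate}
For $t\ge0$ and $I=[s_1,s_2]\subset[-t,\infty)$ we define the increment
\[
\cI_t(I):=S(-s_2)u(t+s_2)-S(-s_1)u(t+s_1).
\]
It is bounded in $\mathcal H$, uniformly in $t$ and $I$.

\begin{lemma}\label{lem.incr}
For each of the three choices the following holds.
\begin{enumerate}
\item For fixed $I$, the increments $\cI_t(I)$ form a precompact subset of $\mathcal H$.
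\item There is $\epsilon>0$ such that, for all large $T$,
\[
|\mathcal B(\cI_t(I),\cI_{t'}(I'))|\le CT^{-\epsilon}
\]
whenever $t,t'\ge0$, $I\subset[-\min\{t,2T\},0]$, $I'\subset[0,2T]$ and $\operatorname{dist}(I,I')\ge T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose first that $S(t)=e^{it\Delta}$. It suffices to show that $\ip{f_j}{\partial^\alpha\cI_{t_j}(I)}\to0$ for $|\alpha|\le1$, any admissible $t_j$, and any $f_j\wto0$ in $L^2$. With $u_j(s):=u(t_j+s)$, Duhamel's formula bounds this pairing by
\[
C\int_I\!\int|e^{is\Delta}f_j|\,A_j\,(|u_j|+|\nabla u_j|)\,dx\,ds,\qquad A_j:=|V|+|\nabla V|+|u_j|^{p-1}.
\]
Let $\kappa>0$. By Lemma~\ref{lem.nobubble} with $\rho=d(p-1)/2$, there is $L$ such that $A_j\le L\mathbf 1_{\{r\le L\}}+\kappa+A_j'$ with $\sup_s\|A_j'(s)\|_{d/2}\le\kappa$. The last two terms contribute at most $C\kappa$, because the other two factors are bounded in $L^\infty(I;L^2)\cap L^2(I;L^q)$. By local smoothing~\cite{CS}, $e^{is\Delta}f_j$ is bounded in $L^2(I;H^{1/2}_{\rm loc})$. The Aubin--Lions lemma then shows that it tends to $0$ in $L^2(I;L^2_{\rm loc})$. Hence the first term contributes $o(1)$.

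For choice (ii), it is now enough to observe that $e^{-i\tau H_c}-e^{i\tau\Delta}$ is compact from $H^1$ to $L^2$. Indeed, $r^{-1}(1-\Delta)^{-1}$ is compact and $r^{-1}(1+H_c)^{-1}$ is bounded on $L^2$, so the two resolvents have a compact difference. Then $f(H_c)-f(-\Delta)$ is compact for every $f\in C_c(\R)$. Cutting off the spectrum at height $L$ changes either group by $O(L^{-1/2})$ as a map from $H^1$ to $L^2$.

(2) For choice (i), Duhamel's formula and the dispersive estimate give the bound $CT^{2-\beta}$.

Assume (A), and put $R:=T^{1/5}$. We claim that for large $T$ and every interval $I_0\subset[0,\infty)$ of length at most $2T$,
\begin{equation}\label{eq.ext}
\int_{I_0}\!\int_{r\ge2R}|u|^2(|u|+|\nabla u|)\,dx\,dt\le CT^{2/5}.
\end{equation}
Since $|\Pi_R|\le C$ and $n>5$, Lemma~\ref{lem.mono} gives $\int_{I_0}\cD_R\,dt\le C$. The function $w:=\zeta_Ru$ solves
\[
(i\partial_t-H_c)w=|u|^2w-[\Delta,\zeta_R]u.
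\]
On $R\le r\le2R$ we have $a_R'\ge(CR)^{-1}$ and $|h|\le C/R$, and so
\[
\|[\Delta,\zeta_R]u\|_{X'}^2\le C\int_{R\le r\le2R}\Bigl(|\partial_ru|^2+\frac{|u|^2}{R^2}\Bigr)dx\le CR\,\cD_R.
\]
Also $\||u|^2w\|_{X'}\le C\|u\|_{L^3(r\ge R)}^2\|w\|_X$. By Lemma~\ref{lem.nobubble}, this term can be absorbed in \eqref{eq.str} when $R$ is large. We obtain $\int_{I_0}\|u\|_{L^6(r\ge2R)}^2\,dt\le CR$. By H\"older's inequality, the left side of \eqref{eq.ext} is at most
\[
C\int_{I_0}\|u\|_{L^6(r\ge2R)}^{3/2}\,dt\le CT^{1/4}R^{3/4}=CT^{2/5},
\]
as claimed.

For choice (ii) we use the kernel bound
\begin{equation}\label{eq.kernel}
|e^{-i\tau H_c}(x,y)|\le C|\tau|^{-3/2}\min\{1,\varrho\}^{3/2},\qquad\varrho:=\frac{|x||y|}{2|\tau|}.
\end{equation}
For $\varrho\ge1$ this is the $L^1\to L^\infty$ estimate of Fanelli, Felli, Fontelos and Primo~\cite[Thm.~1.11]{FFFP}. Their representation formula~\cite[Thm.~1.3]{FFFP} also bounds the kernel by
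\[
C|\tau|^{-3/2}\sum_{l\ge0}(2l+1)\varrho^{-1/2}|\mathrm J_{\nu_l}(\varrho)|,\qquad\nu_l:=\sqrt{(l+1/2)^2+c}\ge\nu>2.
\]
The Bessel functions satisfy $|\mathrm J_{\nu_l}(\varrho)|\le(\varrho/2)^{\nu_l}/\Gamma(\nu_l+1)$, which gives \eqref{eq.kernel} for $\varrho\le1$.

The source in Duhamel's formula for $H_c$ is $(V-cr^{-2})u+|u|^2u$. By Hardy's inequality it is bounded in $L^1\cap X'$. Thus $\mathcal B(\cI_t(I),\cI_{t'}(I'))$ is the integral of the two sources against the kernel in \eqref{eq.kernel}, with $|\tau|\ge T$. (To justify this, remove a small ball around the origin from the sources and pass to the limit using \eqref{eq.str}.) The region $|x|,|y|\le2R$ contributes at most
\[
CT^2\,T^{-3/2}(R^2/T)^{3/2}=CT^{-2/5}.
\]
By \eqref{eq.ext}, the remaining region contributes at most $CT^{-3/2}\,T\,T^{2/5}=CT^{-1/10}$.

For choice (iii) we write $\nabla F(u)=F_0+F_1+F_2$, where
\[
F_0:=\mathbf 1_{\{r\le T/2\}}\nabla F(u),\qquad F_1:=\mathbf 1_{\{r>T/2\}}\nabla(|u|^2u),\qquad F_2:=\mathbf 1_{\{r>T/2\}}\nabla(Vu).
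\]
On the time intervals in question, $\|F_0\|_{L^1L^1}\le CT$, $\|F_1\|_{L^1L^1}\le CT^{2/5}$ and $\|F_2\|_{L^1L^2}\le C/T$. The increments are bounded in $H^1$, so omitting $F_2$ from both Duhamel integrals changes $\mathcal B$ by $O(1/T)$. The kernel of $\zeta(\sqrt{-\Delta})e^{i\tau\Delta}$ is $O(|\tau|^{-3/2})$, because $\zeta(\sqrt{-\Delta})$ is convolution with a finite measure. For $|x-y|\le|\tau|$ it is $O(|\tau|^{-3})$ by nonstationary phase, since the phase $(x-y)\cdot\xi-\tau|\xi|^2$ has gradient of size at least $|\tau||\xi|$ on $|\xi|\ge1$. Hence the pairing of $F_0$ with $F_0$ is $O(1/T)$, and the pairings involving $F_1$ are $O(T^{-1/10})$.
\end{proof}

\begin{proposition}\label{prop.compact}
Let $v(t):=u(t)-e^{it\Delta}u_+$. Then $\{v(t)\colon t\ge0\}$ is precompact in $H^1$. Every limit point as $t\to\infty$ is the initial value of a compact solution of mass $M(u_0)-M(u_+)$.
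\end{proposition}

\begin{proof}
Let $t_j\to\infty$. After passing to a subsequence, $u(t_j+s)\wto U(s)$ in $H^1$ for all $s\in\R$, where $U$ solves \eqref{eq.NLS}. We show that $v(t_j)\to U(0)$ in $H^1$.

For each of the three choices there is $\hat u\in\mathcal H$ such that, in $\mathcal H$,
\begin{equation}\label{eq.hat}
S(-t)u(t)\wto\hat u,\qquad S(t)\hat u-e^{it\Delta}u_+\to0\qquad(t\to\infty).
\end{equation}
For (i) and (iii) take $\hat u=u_+$. For (ii), note that multiplication by $r^{-2}$ maps $X$ to $X'$. By \eqref{eq.str} for $H_c$ and for $-\Delta$, both $e^{itH_c}e^{it\Delta}$ and its adjoint converge strongly on $L^2$. We take $\hat u:=\lim_{t\to\infty}e^{itH_c}e^{it\Delta}u_+$. In all three cases $S(t)\to0$ weakly, by the dispersive estimates. Hence
\[
v_j:=u(t_j)-S(t_j)\hat u\wto U(0).
\]

Let $y_j(s):=S(-s)u(t_j+s)$ for $s\ge-t_j$, and $y_j(s):=y_j(-t_j)=S(t_j)u_0$ for $s<-t_j$. With $y_{jk}:=y_j-y_k$, we define
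\[
\Phi_{jk}(T):=\mathcal B\bigl(y_{jk}(0)-y_{jk}(-T),\,y_{jk}(0)-y_{jk}(T)\bigr).
\]
For fixed $T$ the increments $y_j(0)-y_j(\pm T)$ converge weakly, and hence strongly by Lemma~\ref{lem.incr}(1). Thus $\Phi_{jk}(T)\to0$ as $j,k\to\infty$. The difference $\Phi_{jk}(2T)-\Phi_{jk}(T)$ consists of pairings of increments over the rectangles $[-2T,-T]\times[0,2T]$ and $[-T,0]\times[T,2T]$. By Lemma~\ref{lem.incr}(2) it is $O(T^{-\epsilon})$, uniformly in $j$ and $k$. Summing over $T,2T,4T,\dots$, we conclude that
\[
\lim_{j,k\to\infty}\Phi_{jk}(\infty)=0.
\]
Here, by \eqref{eq.hat} and with $f:=\hat u-u_0$,
\[
\Phi_{jk}(\infty):=\lim_{T\to\infty}\Phi_{jk}(T)=\mathcal B\bigl(v_j-v_k+S(t_j)f-S(t_k)f,\;v_j-v_k\bigr).
\]
We have $\mathcal B(S(t_j)f,v_j)=\mathcal B(f,S(-t_j)u(t_j)-\hat u)\to0$. The terms $\mathcal B(S(t_j)f,v_k)$ and $\mathcal B(S(t_k)f,v_j)$ vanish if we let first $k\to\infty$ and then $j\to\infty$. By weak lower semicontinuity,
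\[
\limsup_{j\to\infty}\mathcal B\bigl(v_j-U(0),v_j-U(0)\bigr)\le\limsup_{j\to\infty}\limsup_{k\to\infty}\mathcal B(v_j-v_k,v_j-v_k)=0.
\]
By \eqref{eq.hat}, we may replace $v_j$ by $v(t_j)$ on the left. The form in (i), and the sum of the forms in (ii) and (iii), control the $H^1$ norm. Hence $v(t_j)\to U(0)$ in $H^1$, and precompactness follows.

For every $s$ we have $v(t_j+s)\wto U(s)$. The orbit of $U$ therefore lies in the compact closure of $\{v(t)\colon t\ge0\}$. Finally, $e^{-it\Delta}u(t)\wto u_+$ gives $M(v(t))\to M(u_0)-M(u_+)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Choose $\delta$ as in Proposition~\ref{prop.rigid}. By Proposition~\ref{prop.compact}, all limit points of $v(t)$ generate compact solutions of the same mass. By Proposition~\ref{prop.rigid}, they all lie in one set $\{e^{-i\theta}Q\colon\theta\in\R\}$, where $Q=0$ or $Q$ is the positive solution of \eqref{eq.Q} with that mass. Since $\{v(t)\colon t\ge0\}$ is precompact, this proves \eqref{eq.SR}.

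If $Q\ne0$, then $\ip Q{u(t)}=e^{-i\theta(t)}M(Q)+o(1)$. For large $t$ we may thus take $-\theta(t)$ to be a $C^1$ argument of $\ip Q{u(t)}$. The free wave tends to $0$ weakly in $H^1$ and strongly in $L^{p+1}$, so
\[
i\frac d{dt}\ip Q{u}=\ip Q{-\Delta u+Vu+|u|^{p-1}u}=\lambda e^{-i\theta(t)}M(Q)+o(1).
\]
Hence $\theta'(t)\to\lambda$. If $Q=0$, then $E(u_0)=\lim_{t\to\infty}E(e^{it\Delta}u_+)=\|\nabla u_+\|_2^2\ge0$. Negative energy therefore forces $Q\ne0$.

Finally, suppose that $\int(V-V_*)\phi^2dx<0$. This integral equals $\ip\phi{(-\Delta+V)\phi}$, so $e_0<0$. The existence of positive solutions is classical; cf.~\cite{RW}. For $\lambda\in(e_0,0)$, the functional $E-\lambda M$ is coercive and weakly lower semicontinuous on $H^1$, because $V\ge0$ outside the unit ball and $p>1$. It is negative at small multiples of the linear ground state. It therefore has a nonzero nonnegative minimizer, which solves \eqref{eq.Q} and is positive by the strong maximum principle.
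\end{proof}

\section{Radial wells near the critical coupling}\label{sect.well}
It remains to verify \eqref{eq.gamma} for the potentials in Theorem~\ref{thm.well}. We use an identity for the derivative of $\gamma$.

\begin{lemma}\label{lem.gamma}
Let $\phi$ be smooth, positive and radial, and put $V_*=\Delta\phi/\phi$ and $\gamma=-r\phi'/\phi$. Then
\[
\bigl(r^{d-1}\phi^2\gamma'\bigr)'=-r^{d-2}\phi^2\,(r^2V_*)'.
\]
\end{lemma}

\begin{proof}
The equation for $\phi$ reads $r\gamma'=\gamma(\gamma-d+2)-r^2V_*$. Differentiating, we get
\[
(r\gamma')'+(d-2-2\gamma)\gamma'=-(r^2V_*)'.
\]
Multiply by $r^{d-2}\phi^2$, whose logarithmic derivative is $(d-2-2\gamma)/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.well}]
We have $W\ge0$, and $g_*$ is the infimum of $\|\nabla f\|_2^2/\int W|f|^2dx$ over $\dot H^1$. Since $W$ is bounded and compactly supported, the infimum is positive and attained. The minimizer $\phi$ solves $-\Delta\phi=g_*W\phi$. It is smooth, can be taken positive, and is unique up to a factor, so it is radial. For $r\ge1$ it is harmonic, and hence a multiple of $r^{2-d}$. Thus $\gamma=d-2=\nu+(d-2)/2$ there.

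It follows that $r^{d-1}\phi^2\gamma'$ vanishes at $r=0$ and for $r\ge1$. By Lemma~\ref{lem.gamma}, its derivative is $g_*r^{d-2}\phi^2(r^2W)'$, which is nonnegative on $[0,r_0]$ and nonpositive afterwards. Therefore $\gamma'\ge0$, and $V_*=-g_*W$ is a critical well.

If $0\le g\le g_*$, then $\partial_r(V-V_*)=(g_*-g)W'\le0$. By Lemma~\ref{lem.small}, the only compact solution is zero. Proposition~\ref{prop.compact} then gives (1).

For (2), take $g^*:=g_*+\delta/\|W\|_{C^1}$, with $\delta$ from Theorem~\ref{thm.main}. For $g_*<g<g^*$ that theorem applies, and $\int(V-V_*)\phi^2dx<0$. The set $\{u_0\colon E(u_0)<0\}$ is open and contains all small nonzero multiples of $\phi$, and $Q\neq0$ on it.
\end{proof}

\end{document}
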